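# Chaos below the stochasticity threshold in the Fermi-Pasta-Ulam problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fermi-Pasta-Ulam $\alpha$-chain with $N$ springs and fixed ends is studied at small energy density $\epsilon$. Simulations have suggested that the largest Lyapunov exponent vanishes for every initial condition below a threshold $\epsilon_c\sim1/N^2$. We prove that for almost every $N$ there is no threshold in this strict sense: every sufficiently low energy surface carries positive topological entropy. The strength of the chaos is governed by the least odd prime factor $p$ of $N$. If $N$ is large compared with $p$ and, for $p\ge5$, is divisible by neither $p+2$ nor $p+4$, then the entropy and the largest exponent on the surface are of order $\epsilon^{(p+2)/4}$, up to a logarithm. If $N$ is a prime or a power of two, both vanish faster than any power of $\epsilon$. Whether they are positive for those lengths is left open.

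## I. Introduction

The chain of Fermi, Pasta and Ulam (FPU) [1] was meant to show how a weak nonlinearity brings a system to equilibrium. It showed recurrences instead, which suggested that the motion might be regular below some energy. Casetti, Cerruti-Sola, Pettini and Cohen [2] examined this for the original $\alpha$-model by following its largest Lyapunov exponent. They found chaos above an energy density $\epsilon_c\sim1/N^2$ and none below it. A finite computation cannot show that an exponent is zero, and they left open whether the threshold is a true one. Three questions remain:

a) Is there an energy below which no orbit is chaotic?

b) If not, how fast does chaos fade as $\epsilon\to0$?

c) Does the answer persist as $N$ grows?

The rigorous literature is concerned with regular motion. Rink [3] and Henrici and Kappeler [4] showed that the fixed-end chain has an integrable quartic normal form, which makes KAM theory applicable at fixed $N$. Results on long-time stability are surveyed in [5].

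The evidence for chaos at small energy is heuristic or numerical. It includes resonance overlap for long waves [6], computed Lyapunov exponents [7], and a wave-turbulence argument against any threshold in the periodic chain [8]. The work closest to ours is that of Bustamante *et al.* [9]. They showed how the exact resonances of the periodic chain depend on the divisors of $N$, and found five-wave resonances for $3\mid N$. The corresponding evolution equations were derived in [10]. We know of no published proof that the fixed-end chain is chaotic at arbitrarily small energy.

We answer a) and c) for almost every $N$, and b) with the exact exponent for a large class of $N$. We first show that a resonance among $p+2$ waves has a nonzero amplitude for every odd prime $p$. Two such resonances behave as weakly coupled pendula. We then construct chaotic orbits by minimizing the action, in a way that confines all the other modes for arbitrarily long times.

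Several of the tools are borrowed. Resonant amplitudes as obstructions to integrability appear in [11], and weakly coupled resonances as a source of chaos in [12]. Constrained minimization with a Melnikov potential is due to Mather and Bessi [13], and was used to produce entropy in [14]. That convexity confines the actions of minimizing orbits goes back to Bernstein and Katok [15].

## II. Model and results

We consider

$$H=\sum_{j=1}^{N-1}\frac{\dot q_j^2}{2}+\sum_{j=0}^{N-1}\Big(\frac{r_j^2}{2}+\frac{\alpha r_j^3}{3}\Big),\qquad r_j=q_{j+1}-q_j,\quad q_0=q_N=0, \tag{1}$$

with $\alpha\ne0$. The normal modes $k=1,\dots,N-1$ have frequencies $\omega_k=2\sin(k\pi/2N)$ and action-angle variables $(I_k,\theta_k)$.

For small $\epsilon$, let $\Sigma_\epsilon$ be the compact component of $\{H=N\epsilon\}$ that surrounds the equilibrium. Let $h(\epsilon)$ be the topological entropy of the flow on $\Sigma_\epsilon$. Let $\Lambda(\epsilon)$ be the supremum of the largest Lyapunov exponent over all initial conditions on $\Sigma_\epsilon$. The variational principle and Ruelle's inequality [16] give $h\le(N-1)\Lambda$.

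**Theorem 1.** *For each odd prime $p$ there is a number $N_0(p)$ with the following property. Let $p$ be the least odd prime factor of $N\ge N_0(p)$. If $p\ge5$, assume that neither $p+2$ nor $p+4$ divides $N$. Then there are $c,C>0$, depending on $N$ and $\alpha$, such that for every sufficiently small $\epsilon>0$*

$$\frac{c\,\epsilon^{(p+2)/4}}{\ln(1/\epsilon)}\le h(\epsilon)\le(N-1)\Lambda(\epsilon)\le C\epsilon^{(p+2)/4}. \tag{2}$$

*One can take $N_0(3)=57$, and (2) also holds for $N=33$.*

**Theorem 2.** *If $N$ is a prime or a power of two, then $\Lambda(\epsilon)=O(\epsilon^n)$ for every $n$.*

**Theorem 3.** *For every $\kappa>0$ there are $\epsilon_0,\beta>0$ and a set of lengths of density greater than $1-\kappa$ with the following property. For each $N$ in the set and each $0<\epsilon<\epsilon_0$, the surface $\{H=N\epsilon\}$ contains a compact invariant set with entropy at least $\epsilon^\beta$.*

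In Theorem 3 the constants do not depend on $N$. In particular, the lengths that could have a strict threshold form a set of density zero.

In Secs. II A–II D we assume the hypotheses of Theorem 1.

### A. Detecting the resonances

Extend $q_j$ to an odd sequence of period $2N$. The elongations then solve

$$\ddot r=\Delta(r+\alpha r^2),\qquad\sum_jr_j=0, \tag{3}$$

on a ring of $2N$ sites, where $\Delta$ is the second difference. Our chain is the fixed set of the reflection $j\mapsto-1-j$.

The linear waves of the ring are $e^{2i(xj-t\sin x)}$. The *label* $x\in(\pi/2N)\mathbb Z$ is taken modulo $2\pi$, and $x\notin\pi\mathbb Z$. Call their amplitudes $a_x$, with $a_{-x}=\bar a_x$. The reflection exchanges $a_x$ and $a_{\pi-x}$ up to a phase. On its fixed set $a_{\pm\pi/2}=0$. Every other $a_x$ is there a nonzero multiple of $\sqrt{I_k}\exp(-i\theta_k\,\mathrm{sgn}\sin x)$, where $k$ is the mode with $x\equiv\pm k\pi/2N\pmod\pi$.

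Put the ring in Birkhoff normal form up to degree $3p+6$, by a transformation that commutes with translations and with the reflection. A monomial $a_{x_1}\cdots a_{x_d}$ can occur only if

$$\sum_l\sin x_l=0,\qquad\sum_lx_l\in\pi\mathbb Z. \tag{4}$$

Restriction to the fixed set gives a normal form $\omega\cdot I+Z_3+Z_4+\cdots$ of the chain ([3], Corollary 5.3). A restricted monomial of degree $d$ is proportional to $e^{i\nu\cdot\theta}$, and we call $\nu$ its *harmonic*. It satisfies $\nu\cdot\omega=0$. Moreover $d-|\nu|$ is even and nonnegative, where $|\nu|=\sum|\nu_k|$.

By [3] and Theorem 1.3 of [4], $Z_3=0$ and $Z_4$ depends only on the actions. In our normalization,

$$Z_4=\frac12I\cdot DI-\frac{\alpha^2}{2N}(\omega\cdot I)^2,\qquad I\cdot DI=\frac{\alpha^2}{N}\Big[\sum_k\big((1+s_k^2)I_k^2+2s_kc_kI_kI_{N-k}\big)-\frac12I_{N/2}^2\Big]. \tag{5}$$

Here $s_k=\sin(k\pi/2N)$, $c_k=\cos(k\pi/2N)$, and the last term is present only for even $N$.

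The symmetric matrix $D$ couples a mode $k$ only to its *partner* $N-k$. Apart from the factor $\alpha^2/N$, its blocks have diagonal entries $1+s_k^2$, $1+c_k^2$ and off-diagonal entry $2s_kc_k$. Their determinant is $2-3s_k^2c_k^2>0$, and their adjugate maps $(s_k,c_k)$ to $(s_k^3,c_k^3)$. The entry of the mode $N/2$ is positive. Hence **$D$ is positive definite and $D^{-1}\omega$ has positive components.**

Define the *class* of a mode $k$ by reducing $k\pi/2N$, modulo $\pi/p$ and up to sign, to the interval $[0,\pi/2p]$. If a mode has class $x$, its partner has class $\pi/2p-x$. For a label $0<x<\pi/2p$, the *polygon*

$$x_l=x+2\pi l/p,\qquad l=0,\dots,p-1,$$

runs through the $p$ modes of class $x$, and $\sum_l\sin x_l=0$. Let $\nu(x)$ be the harmonic of $\prod_la_{x_l}$. It has $p$ entries $\pm1$, and the rest are zero.

**Lemma 1.** *Every monomial of the restricted normal form with degree at most $p+1$ has harmonic zero.*

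*Proof.* For $p=3$ this is (5). Let $p\ge5$, and suppose that $\nu\cdot\omega=0$ with $0<|\nu|\le p+1$. Then

$$\sum_k\nu_k(\zeta^k-\zeta^{-k})=0,\qquad\zeta=e^{i\pi/2N}.$$

Split this sum, which has at most $2p+2$ terms, into vanishing sums that have no vanishing proper subsum.

We use the theorem of Conway and Jones [17]. In such an irreducible sum of $n$ roots of unity with rational coefficients, the least common order of the ratios of the roots is squarefree, and its prime factors $p'$ satisfy $\sum(p'-2)\le n-2$.

Here that order divides $4N$. Two odd prime factors would contribute at least $(p-2)+(p+4)>2p$, so there is at most one. No two of our roots are opposite, since all lie in the right half-plane. By irreducibility of the cyclotomic polynomial, each subsum is therefore a multiple of the sum of the vertices of a regular $p'$-gon, for a prime $p'\ge p$. Signs are absorbed in the coefficients.

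The roots of a subsum either coincide with their complex conjugates as a set or are disjoint from them. The first case is impossible, because $p'$ is odd and $\zeta^0$ does not occur. So the subsum involves $p'$ different modes, and $p'=p$. What remains of $\nu$ after removing these modes is a relation involving at most one frequency, and is therefore zero. Thus $\nu=\pm\nu(x)$ for some $x$.

By parity the degree of the monomial is $p$. The second rule in (4) then reads $\sum\sigma_lx_l\in\pi\mathbb Z$ for some signs $\sigma_l$. It gives $nx\in(\pi/p)\mathbb Z$, where $n=\sum\sigma_l$ is odd. If $|n|<p$, then $n$ is prime to $2N$. If $|n|=p$, all the signs agree and $px\in\pi\mathbb Z$. In both cases $x\in(\pi/p)\mathbb Z$, a contradiction. ∎

### B. Strength of a resonance

Let $0<x<\pi/2p$, put $y=-px/2$, and suppose that both are labels. The monomial

$$a_y\,a_{y+\pi}\prod_{l=0}^{p-1}a_{x_l} \tag{6}$$

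has degree $p+2$ and satisfies (4).

**Lemma 2.** *The coefficient of (6) in the normal form of the ring is nonzero if $p=3$. For any odd prime $p$, it is nonzero when $x$ is smaller than a positive constant depending only on $p$.*

*Proof.* Treat $a_x$ and $a_{-x}$ as independent. In normal-form coordinates, give an initial amplitude $\tau_b$ to each wave $b\in\mathcal S=\{x_0,\dots,x_{p-1},y\}$, and zero amplitude to all the others. We compute modulo the squares $\tau_b^2$. For $S\subset\mathcal S$ put

$$x_S=\sum_{b\in S}b,\qquad\Omega_S=\sum_{b\in S}\sin b,\qquad\tau_S=\prod_{b\in S}\tau_b,$$

and suppose that

$$\Omega_S^2\ne\sin^2x_S\qquad\text{for }2\le|S|\le p. \tag{7}$$

By (4), the normal form then produces no force proportional to $\tau_S$ for these $S$. The only nonlinear effect comes from (6). It makes $a_{-y-\pi}$ grow like $t\tau_{\mathcal S}$, at a rate proportional to the coefficient we want.

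Return to the original variables. The transformation commutes with translations, so the $\tau_S$-term of $r_j$ has the form $b_S\,e^{2i(x_Sj-\Omega_St)}$, apart from the secular term at $S=\mathcal S$. Scale the $\tau_b$ so that $b_S=1$ for $|S|=1$. Substitution in (3) gives, for $2\le|S|\le p$,

$$b_S=\alpha g_SF_S,\qquad F_S=\sum_{\emptyset\ne T\subsetneq S}b_Tb_{S\setminus T},\qquad g_S=\frac{\sin^2x_S}{\Omega_S^2-\sin^2x_S}. \tag{8}$$

For $S=\mathcal S$ we have $\Omega_S^2=\sin^2x_S=\sin^2y\ne0$, and the same substitution shows that the secular rate is a nonzero multiple of $F_{\mathcal S}$. It suffices to prove (7) and $F_{\mathcal S}\ne0$.

*General $p$.* All the quantities in (8) are rational functions of $\zeta=e^{ix/2}$, independent of $N$. Let $\zeta\to\infty$.

- If $S$ lies in the polygon and $|S|\ge2$, then $\sin x_S$ has order $\zeta^{2|S|}$, while $\Omega_S=O(\zeta^2)$. Hence $g_S\to-1$.
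- If $S$ consists of $y$ and $n$ vertices, with $1\le n\le p-1$, then $\Omega_S$ has order $\zeta^p$, while $\sin x_S=O(\zeta^{|2n-p|})$. Hence $g_S\to0$.

In particular no denominator vanishes identically. By induction, $b_S$ tends to a positive multiple of $(-\alpha)^{|S|-1}$ in the first case, and to zero in the second. Therefore

$$\lim F_{\mathcal S}=2\lim b_{\{x_0,\dots,x_{p-1}\}}\ne0.$$

A nonzero rational function has finitely many zeros and poles. So (7) and $F_{\mathcal S}\ne0$ hold for all sufficiently small $x>0$.

*The case $p=3$.* For a pair of labels with $b+b'\notin2\pi\mathbb Z$, condition (7) holds and

$$g_{\{b,b'\}}=\tfrac12(\csc b\,\csc b'+\cot b\,\cot b'-1).$$

This applies to every pair among the five labels of (6), since $0<x<\pi/6$. By (4), a triple has the same $g$ as the complementary pair. Thus $F_{\mathcal S}/8\alpha^2$ is the sum of $g_Sg_{S'}$ over the 15 unordered choices of two disjoint pairs $S,S'$.

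Put $T=\cot y$ and $U=\cot3x$, so that $2UT=1-T^2$. The numbers $\cot x_l$ have elementary symmetric functions $3U,\,-3,\,-U$, and $\sum\sin x_l=\sum\cos x_l=0$. Summing over the three pairs of vertices, with $x_{l''}$ the remaining vertex, we get

$$\sum g_{\{x_l,x_{l'}\}}=-3,\qquad\sum g_{\{x_l,x_{l'}\}}\cot x_{l''}=-3U.$$

Also $g_{\{y,y+\pi\}}=-1$, and the two values of $g$ for $x_l$ paired with $y$ or $y+\pi$ are $\frac12(T\cot x_l-1\pm\csc x_l\csc y)$. The 15 terms fall into three groups:

- The three terms in which $y$ is paired with $y+\pi$ add up to $3$.
- The six terms in which exactly one of them is paired with a vertex add up to $3-3UT=\frac32(1+T^2)$.
- The six terms in which both are paired with vertices add up to $\frac12(3-3T^2-6UT)=0$.

Hence $F_{\mathcal S}=12\alpha^2(3+\cot^2y)\ne0$. ∎

We now select two resonances. Put $z=\pi/N$ and

$$\nu_1=\nu(2z),\qquad\nu_2=\nu(pz).$$

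Take $N_0(p)>2p^3$, and so large that Lemma 2 applies to $x=2z$ and $x=pz$. For $p=3$ this allows $N_0=57$. The part of $Z_{p+2}$ with harmonic $\nu_i$ is

$$L_i(I)\,e^{i\nu_i\cdot\theta}\prod_{k\in\mathrm{supp}\,\nu_i}\sqrt{I_k},$$

where $L_i$ is a linear form.

**Lemma 3.** *The matrix $D$ is diagonal on the $2p+1$ distinct modes consisting of $\mathrm{supp}\,\nu_1$, $\mathrm{supp}\,\nu_2$ and the mode $p^2$. The form $L_1$ involves exactly one mode of $\nu_2$. The form $L_2$ involves the mode $p^2$ and no mode of $\nu_1$.*

*Proof.* The three classes $2z$, $pz$, $p^2z/2$ are distinct and smaller than $\pi/4p$. The partner classes are larger than $\pi/4p$. This proves the first statement.

Consider a monomial of the ring that restricts to the polygon of $x$ times the action of the mode with label $y_0+2\pi l_0/p$. The second rule in (4) requires

$$\sum_l\sigma_lx_l+n'(y_0+2\pi l_0/p)\in\pi\mathbb Z,\qquad\sigma_l=\pm1,\quad n'\in\{0,\pm2\}. \tag{9}$$

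Hence $nx+n'y_0\in(\pi/p)\mathbb Z$, where $n=\sum\sigma_l$ is odd. We need the three cases

$$(x,y_0)=(2z,pz),\quad(pz,2z),\quad(pz,p^2z/2).$$

In each of them $|nx+n'y_0|\le2p^2z<\pi/p$, so $nx+n'y_0=0$. In the second case this is impossible by parity.

In the other two cases $y_0=px/2$. All the $\sigma_l$ must then agree, and (9) forces $l_0=0$. The only monomials left are (6) and its mirror image. By reflection symmetry they have the same restriction, which is nonzero by Lemma 2.

For $N=33$ the two inequalities are replaced by inspection. In units of $z$ the classes are $2,3,9/2$, and their partners are $7/2,5/2,1$. The values of $|nx+n'y_0|$ lie in $\{0,1,\dots,9,12,13,18\}$, which contains no positive multiple of $\pi/3z=11$. ∎

### C. Two weakly coupled pendula

Replace $H$ by $\hat H=H+\alpha^2H^2/2N$. On $\Sigma_\epsilon$ this multiplies the vector field by the constant $1+\alpha^2\epsilon$. The quartic normal form becomes $\frac12I\cdot DI$, which is strictly convex. Lemma 1 and the forms $L_i$ are unaffected.

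Let $\mathcal V$ be the subspace $\nu_1\cdot DX=\nu_2\cdot DX=0$. It contains the positive vector $D^{-1}\omega$. By Lemma 3, $L_2$ is nonzero on the unit vector of the mode $p^2$, which lies in $\mathcal V$. Similarly, $L_1$ is nonzero on a suitable vector of $\mathcal V$ supported on two modes of $\nu_2$.

We can therefore fix $X_0\in\mathcal V$, with positive components, such that $L_1(X_0)L_2(X_0)\ne0$ and

$$\nu\cdot DX_0\ne0\qquad\text{for all integer vectors }\nu\notin\mathbb Z\nu_1+\mathbb Z\nu_2. \tag{10}$$

Indeed, these conditions exclude only countably many proper subspaces of $\mathcal V$.

Put

$$I=\rho^2X,\qquad\delta=\rho^{(p-2)/2},\qquad\phi_i=\nu_i\cdot\theta,$$

with $\rho$ small and $X$ near $X_0$. Then $\hat H=\rho^2\omega\cdot X+\rho^4K$. By Lemma 1, the angle-dependent part of $K$ is $O(\delta^2)$. Let $K_*(X)$ be the part of the truncated normal form that is independent of the angles. It is a polynomial in $\rho^2$, equal to $\frac12X\cdot DX$ at $\rho=0$.

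We next remove all harmonics outside $\mathbb Z\nu_1+\mathbb Z\nu_2$, order by order in $\rho$, up to an error $O(\rho^{3p+3})$. Only finitely many divisors $\nu\cdot DX$ occur. By (10) they are bounded away from zero in a fixed neighborhood of $X_0$. All the harmonics involved are orthogonal to $\omega$, so $\omega\cdot X$ is preserved.

The generating function is $O(\delta^2)$, and its bracket with $K_*$ contains only the harmonics being removed. The retained part of $K$ therefore changes by $O(\delta^4)$. Harmonics $n_1\nu_1+n_2\nu_2$ with $|n_1|+|n_2|\ge2$ have degree at least $2p$, so they too are $O(\delta^4)$. We obtain

$$K=K_*(X)+\delta^2\,\mathrm{Re}\sum_{i=1,2}A_i(X)e^{i\phi_i}+\delta^4K_1(X,\phi)+O(\rho^{3p+3}). \tag{11}$$

The functions $A_i$ and $K_1$ are analytic in $\rho$ as well, and $A_i=2L_i\prod\sqrt{X_k}$ at $\rho=0$.

The implicit function theorem gives $X_*=X_0+O(\rho^2)$, analytic in $\rho^2$, at which $\nu_1\cdot\nabla K_*=\nu_2\cdot\nabla K_*=0$. Write

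$$X=X_*+\delta(Y_1\nu_1+Y_2\nu_2+P),$$

where $P$ has zero component on one chosen mode of each polygon. The angles conjugate to $J=(Y,P)$ are $(\phi,Q)$, where $Q$ consists of the $\theta_k$ of all but the two chosen modes.

Subtract a constant from $\hat H$, divide by $\rho^4\delta^2$, and measure time in units of $\rho^{-(p+2)/2}$. After shifting each $\phi_i$ by a constant, the Hamiltonian is

$$\mathcal H=\Gamma\cdot P+\mathcal K(J,\phi)+R(J,\phi,Q). \tag{12}$$

On bounded sets of $J$ it has the following properties.

**(i)** The constant vector $\Gamma$ is $O(\rho^{-(p+2)/2})$, and $\|R\|_{C^2}\le\eta=C\rho^{2p+5}$. In particular $\eta^{1/4}|\Gamma|\to0$ as $\rho\to0$.

**(ii)** With all its derivatives, $\mathcal K$ converges to

$$\mathcal K_0=\tfrac12J\cdot GJ+\sum_iB_i^0(\cos\phi_i-1),$$

where $G$ is positive definite and $B_i^0>0$.

**(iii)** At $P=0$,

$$\mathcal K=\sum_{i=1,2}\Big[\tfrac12G_iY_i^2+B_i(\cos\phi_i-1)\Big]+\mu W(Y,\phi). \tag{13}$$

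The constants $G_i$ and $B_i$ have positive limits, $\mu\to0$, and $\mu\ge\delta$. The function $W$ converges, with its derivatives, to

$$W_0=Y_2f(Y_1,\phi_1)+W_1(Y_1,\phi_1)+W_2(Y_2,\phi_2).$$

Here either $f=\pm Y_1$, or $f=\mathrm{Re}(\gamma e^{i\phi_1})$ with $\gamma\ne0$.

Only (iii) needs comment. Take $G_i=\nu_i\cdot K_*''(X_*)\nu_i$ and $B_i=|A_i(X_*)|$. Taylor expansion of (11) shows that the rest is

$$G_{12}Y_1Y_2+\delta\sum_{i,j}Y_j\,\mathrm{Re}\big[(\nu_j\cdot\nabla A_i)e^{i\phi_i}\big]+o(\delta),\qquad G_{12}=\nu_1\cdot K_*''(X_*)\nu_2,$$

with the constant phase shifts absorbed in $A_i$. By Lemma 3, at $\rho=0$ we have

$$G_{12}=0,\qquad\nu_1\cdot\nabla A_2=0,\qquad\nu_2\cdot\nabla A_1\ne0.$$

Now $G_{12}$ is analytic in $\rho^2$, while $\delta$ is a half-odd-integer power of $\rho$. So $|G_{12}|/\delta$ tends either to infinity or to zero. Taking $\mu=\max(|G_{12}|,\delta)$ gives the two forms of $f$.

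We shall keep the first pendulum near its separatrix and let the second rotate with energy $e>0$. The corresponding momenta and velocities are

$$\bar Y_1=2\sqrt{B_1/G_1}\,\Big|\sin\frac{\phi_1}2\Big|,\qquad\bar Y_2=\sqrt{\frac{2\,[e+B_2(1-\cos\phi_2)]}{G_2}},\qquad v_i=G_i\bar Y_i.$$

Put

$$W^\circ(\phi_2)=W\big|_{Y_1=\phi_1=0,\ Y_2=\bar Y_2},\qquad\tilde W(\phi)=W(\bar Y,\phi)-W^\circ(\phi_2).$$

Then $|\tilde W|\le Cv_1(\phi_1)$.

In the limit $\rho=0$, let $\phi^s(t)$ solve $\dot\phi=v(\phi)$ with $\phi^s(0)=(\pi,s)$, and define

$$M_\pm(s)=-\int_{\pm t>0}\tilde W_0(\phi^s(t))\,dt,\qquad M=M_++M_-.$$

The function $M$ is the Melnikov potential. It is continuous and $2\pi$-periodic.

**Lemma 4.** *One can choose $e>0$ so that $M$ is not constant.*

*Proof.* Up to a constant,

$$M(s)=-\int F(t)\,\bar Y_2(\phi_2^s(t))\,dt,$$

where $F=f-f(0,0)$ is evaluated along the separatrix. The function $F$ is not identically zero and decays exponentially. Its Fourier transform is therefore analytic and has isolated real zeros.

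As $e$ varies, the rotation frequency of the second pendulum takes all positive values. Choose it to avoid these zeros. Changing $s$ translates the periodic function $\bar Y_2(\phi_2^s(t))$ in time. For $s=0$ this function is even and strictly monotone on a half period, so its first Fourier coefficient is nonzero. Hence $M$, as a function of the time translation, has a nonzero first Fourier coefficient. ∎

### D. Chaotic orbits and their trapping

Fix $e$ as in Lemma 4. We show that the level $\mathcal H=e$ has entropy at least $c/\ln(1/\mu)$. Below, constants are independent of $\rho$, and $o(1)$ refers to $\rho\to0$.

**Step 1: the Lagrangians.** Choose $J_0$ so that $\mathcal K_0\le e+1$ implies $|J|<J_0$. Multiply $\mathcal K-\mathcal K_0$ and $R$ by a fixed cutoff in $J$ that equals one for $|J|\le J_0$. For small $\rho$ the Hamiltonian is now globally defined, and its Hessian in $J$ lies between two positive constants. Step 4 will show that our orbits never meet the cutoff.

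Let $\mathcal L$ be the Legendre transform of $\mathcal H-e$. Let $\ell(\phi,\dot\phi)$ be that of $\mathcal K(Y,0,\phi)-e$, and let $Y(\phi,\dot\phi)=\partial\ell/\partial\dot\phi$. Put

$$V(\phi,\dot\phi)=\Gamma+\partial_P\mathcal K\big(Y(\phi,\dot\phi),0,\phi\big),\qquad u=\dot Q-V,\qquad w=\dot\phi-v(\phi).$$

When $R=0$, the minimum of $\mathcal L$ over $\dot Q$ equals $\ell$ and is attained at $u=0$. Uniform convexity and $|R|\le\eta$ then give

$$c|u|^2-\eta\le\mathcal L-\ell\le C|u|^2+\eta. \tag{14}$$

At $Y=\bar Y$ and $P=0$ we have $\mathcal K-e=\mu W$ and $\partial_Y\mathcal K=v+O(\mu)$. Hence $\ell-\bar Y\cdot\dot\phi+\mu W(\bar Y,\phi)$ lies between two positive constants times $|w+O(\mu)|^2$.

Lift $\phi$ to the plane, keeping $Q$ on its torus. From both $\ell$ and $\mathcal L$ subtract

$$\bar Y\cdot\dot\phi-\mu W^\circ\dot\phi_2/v_2,$$

and keep their names. This expression is a total time derivative, so it does not affect problems with fixed ends. Since $\dot\phi_2/v_2=1+w_2/v_2$, we now have

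$$c|w|^2-C\mu^2\le\ell+\mu\tilde W\le C|w|^2+C\mu^2. \tag{15}$$

**Step 2: a single leg.** Let $s_0$ be a maximum point of $M$. Let $m=\lceil C_0\ln(1/\mu)\rceil$, where $C_0$ is a large constant. A *word* is a sequence of integers $0=n_0<n_1<\dots<n_k$ whose gaps are $m$ or $2m$. It defines the *gates*

$$\phi_1=(2j+1)\pi,\qquad\phi_2=2\pi n_j+s,\qquad s_0\le s\le s_0+2\pi.$$

A *leg* is a path, of any duration $\tau$, from one gate to the next.

By (14) and (15), both Lagrangians are at least $c|w|^2-C\mu$. Along a leg, $\phi_2$ advances by an amount of order $m$, and $v_2$ lies between positive constants. The Cauchy–Schwarz inequality then gives

$$\int|w|^2\,dt\ge c\tau\quad\text{if }\tau\ge Cm,\qquad\int|w|^2\,dt\ge cm^2/\tau\quad\text{if }\tau\le cm.$$

So the action of a leg is bounded below, and it tends to infinity as $\tau\to0$ or $\tau\to\infty$. A leg with action at most $1$ has $cm\le\tau\le Cm$.

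Let $d(s,s')$ be the infimum of $\int\ell\,dt$ over the legs with end parameters $s$ and $s'$. We claim that, uniformly in $s$, $s'$ and the choice of gap,

$$d(s,s')=\mu\,[M_+(s)+M_-(s')+o(1)]. \tag{16}$$

For the upper bound, let $\phi_2$ follow $v_2$ exactly, which fixes $\tau$. Let $\phi_1$ follow $v_1$ forward from the first gate and backward from the second. Join the two pieces linearly over a unit time in the middle. Both are there within $Ce^{-cm}\le\mu$ of the same multiple of $2\pi$. By (15), the action is $-\mu\int\tilde W\,dt+O(\mu^2m)$, which has the form (16).

For the lower bound, take any leg with action $O(\mu)$. Then (15) gives $\int|w|^2\,dt\le C\mu m$, and so

$$\int|w|\,dt\le Cm\sqrt\mu=o(1). \tag{17}$$

Fix a time $T$. By Gronwall's inequality, the leg stays within $o(1)$ of a translate of $\phi^s$ during its first $T$ units of time. It stays within $o(1)$ of a translate of $\phi^{s'}$ during its last $T$ units. In between,

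$$\int_T^{\tau-T}|\tilde W|\,dt\le C\int_T^{\tau-T}(\dot\phi_1-w_1)\,dt\le Ce^{-cT}+o(1).$$

Use (15), and let first $\rho\to0$ and then $T\to\infty$. This proves (16).

We also record the shape of such a leg. Since $v_i\ge0$, (17) shows that both angles increase, up to errors $o(1)$. Hence, for $T\le t\le\tau-T$, the angle $\phi_1$ is within $Ce^{-cT}+o(1)$ of the multiple of $2\pi$ between the two gates.

**Step 3: many legs.** Fix a word with $k\ge k_0=\lceil\eta^{-1/2}\rceil$ gaps. Fix endpoints $(\phi,Q)$ on its first and last gates, using the same initial point for all words. Minimize $\int\mathcal L\,dt$ over the paths that pass through the gates in order. The durations, the intermediate parameters $s_j$ and the intermediate values of $Q$ are all free. A minimizer exists by Tonelli's theorem, the bounds of Step 2, and compactness of the gates.

Any path $\phi(t)$ of duration $\tau$ can be completed to a path joining two prescribed values of $Q$, with $u$ constant and $|u|\le C/\tau$. This is because $Q$ lies on a torus. By (14), its $\mathcal L$-action exceeds its $\ell$-action by at most

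$$C/\tau+\eta\tau. \tag{18}$$

Apply this first to the test leg of Step 2. Every leg of the minimizer then has action at most $1$, and so lasts a time of order $m$.

Next apply it to a block of $k_0$ consecutive legs. Let $\phi'$ be any path through the same gates, with the same two ends as the block and with legs of duration of order $m$. For $\tau$ of order $k_0m$, (18) is $O(m\sqrt\eta)$. Minimality and (14) give

$$\int_{\rm block}\ell(\phi,\dot\phi)\,dt+c\int_{\rm block}|u|^2\,dt\le\int\ell(\phi',\dot\phi')\,dt+Cm\sqrt\eta. \tag{19}$$

By (i) and $\mu\ge\delta$, the last term is $o(\mu)$. Three choices of $\phi'$ give what we need.

- Taking $\phi'=\phi$ shows that $\int|u|^2\,dt\le Cm\sqrt\eta$ on every leg.
- Changing one leg shows that every leg has $\ell$-action at most $d+o(\mu)$. It therefore has the shape found in Step 2.
- Changing the two legs next to an intermediate gate, and using (16), shows that $M(s_j)\le\min M+o(1)$.

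Since $M$ is not constant and is maximal at both ends of a gate, each $s_j$ stays a fixed distance from these ends. None of these estimates depends on $k$.

**Step 4: the minimizers are orbits of the chain.** Near each intermediate gate the minimizer is close to a translate of $\phi^{s_j}$, which crosses the interior of the gate. Every sufficiently small variation therefore still passes through all the gates. The minimizer is thus an unconstrained critical point of the action with free duration. So it solves Hamilton's equations, with $\mathcal H=e$.

Each leg contains an instant at which $|u|\le C\eta^{1/4}$. Uniform convexity gives $|P|\le C(|u|+\eta)$, and $|\dot P|=|\partial_QR|\le C\eta$. It follows that $|P|\le C\eta^{1/4}$ along the whole orbit.

By (i), $\Gamma\cdot P=o(1)$. Conservation of $\mathcal H$ then gives $\mathcal K_0\le e+1$, so $|J|<J_0$. The cutoff is never reached, however long the word.

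**Step 5: counting.** We have $2^k$ orbit segments, each of duration at most $Cmk$, all starting from the same angles. Suppose two words first differ in the gap after gate $j$, the first having gap $m$ and the second $2m$.

At its gate $j+1$, the first orbit has $\phi_1=(2j+3)\pi$. At comparable values of $\phi_2$, the second is in the middle of a leg, where $\phi_1=(2j+2)\pi+o(1)$. So the lifted angles reach mutual distance $1$ before either segment ends. At the first such instant, their distance on the torus is also $1$.

The segments are therefore separated in phase space by a distance independent of $k$. Letting $k\to\infty$, the entropy in the scaled time is at least $(\ln2)/Cm$.

Finally, the value of $H$ on the level $\mathcal H=e$ is continuous in $\rho$ and asymptotic to $\rho^2\,\omega\cdot X_0$. Every small $\epsilon$ therefore occurs, with $\rho$ of order $\sqrt\epsilon$. Restoring the unit of time gives the lower bound in (2).

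### E. Upper bound on the Lyapunov exponents

Use complex normal-form coordinates $a_k$ for the chain, with $I_k=|a_k|^2$. By Lemma 1,

$$H=H_*(I)+O(|a|^{p+2}),$$

and $|a|\le C\sqrt\epsilon$ on $\Sigma_\epsilon$. A tangent vector $\xi$ along any orbit satisfies

$$\dot\xi_k=-i\frac{\partial H_*}{\partial I_k}\,\xi_k-ia_k\sum_l\frac{\partial^2H_*}{\partial I_k\partial I_l}\,dI_l(\xi)+O(\epsilon^{p/2})|\xi|.$$

The first term is a rotation and does not change $|\xi|$. Moreover $\dot I_l$ is a function of $a$ that vanishes to order $p+2$, so its differential is $O(|a|^{p+1})$. Hence

$$\frac d{dt}|\xi|\le C\epsilon^{1/2}|dI(\xi)|+C\epsilon^{p/2}|\xi|,\qquad\frac d{dt}|dI(\xi)|\le C\epsilon^{(p+1)/2}|\xi|.$$

The norm $|\xi|+\epsilon^{-p/4}|dI(\xi)|$ therefore grows at a rate at most $C\epsilon^{(p+2)/4}$. At fixed $\epsilon$ it is equivalent to $|\xi|$. This completes the proof of Theorem 1.

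If $N$ is a prime or a power of two, the frequencies $\omega_k$ are linearly independent over the rationals [18]. The normal form then depends only on the actions at every degree. The same estimate holds with $p$ replaced by any odd integer, which proves Theorem 2.

### F. $N$-dependence

If $N'$ divides $N$, an odd sequence of period $2N'$ is also an odd sequence of period $2N$. The chain of length $N'$ is thus an invariant subsystem of the chain of length $N$, **with the same energy density**. For example, all multiples of $33$ obey the lower bound $c\,\epsilon^{5/4}/\ln(1/\epsilon)$, with the same $c$ and in the same interval of $\epsilon$.

To prove Theorem 3, use the divergence of the sum of the reciprocals of the primes. Choose a finite set $\mathcal P$ of odd primes with

$$\prod_{p\in\mathcal P}(1-1/p)<\kappa/2.$$

Choose a second finite set $\mathcal P'$ of primes with the same property, all larger than $p+4$ and $N_0(p)$ for every $p\in\mathcal P$.

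The integers divisible by a prime from each set have density greater than $1-\kappa$. Each is a multiple of one of the finitely many lengths $pp'$, with $p\in\mathcal P$ and $p'\in\mathcal P'$. Theorem 1 applies to all these lengths. Taking $\beta>(\max\mathcal P+2)/4$ and $\epsilon_0$ small enough proves Theorem 3. ∎

## III. Discussion

1. For almost every $N$, no energy is so low that all Lyapunov exponents vanish. We do not show that the chaotic orbits have positive volume. Our result is compatible with KAM tori filling most of the surface [3,4]. The law $\epsilon_c\sim1/N^2$ of [2] may still describe typical initial conditions, and we neither derive nor exclude that.

2. The lengths used in [2], from $8$ to $128$, are all powers of two. They fall under Theorem 2, and we have not proved that they are chaotic at small energy. The theorems do show that these lengths are exceptional. For $N=32$ every exponent is smaller than any power of $\epsilon$, whereas for $N=33$ some orbits have an exponent $\epsilon^{5/4+o(1)}$.

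3. The chaos found here does not produce equipartition along the segments we construct. However long they are, their actions stay within a relative distance $o(1)$ of $\rho^2X_0$. The vector $X_0$ can be chosen with most of the energy in the single mode $p^2$. The confinement comes from the convexity of $D$, the same property that underlies Nekhoroshev estimates. For minimizing orbits it holds with no limit on the time.

4. The two bounds in (2) differ by a logarithm, and we have not estimated their constants. The condition on $p+2$ and $p+4$ is used only in Lemma 1, to exclude short relations that mix two primes. The exact exponent for the lengths it excludes remains to be found.
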